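\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\1}[1]{{\mathbf 1}\{#1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\ES}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ex}{T^{\mathrm{ex}}}
\newcommand{\step}[1]{\medskip\noindent{\it #1.}}

\title[Weak transience and local trapping]{Weak transience and local trapping for elliptic random walks in random environments in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environments, ballisticity, ellipticity, Dirichlet environment}

\begin{document}

\begin{abstract}
We study directionally transient random walks in i.i.d.\ elliptic environments on $\Z^d$, $d\ge2$, whose transition probabilities have some negative moment. The probability that such a walk advances by $L$ and later falls behind its starting point tends to zero. We prove that if it does so at any polynomial rate, then Sznitman's condition $(T')$ holds. The walk is then ballistic as soon as the exit times of all boxes have a moment of some common order larger than one. We verify the hypothesis for every Dirichlet environment with nonzero drift, which identifies the ballistic regime of that model in dimension two. We also disprove the conjecture of Fribergh and Kious that the exit time of a unit hypercube decides ballisticity: the speed can vanish even when every finite set has an integrable exit time.
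\end{abstract}

\maketitle

\section{Introduction}

A directionally transient random walk in a random environment (RWRE) on $\Z^d$, $d\geq 2$, can have zero speed when its transition probabilities are not bounded below. The known general criteria for positive speed in this setting \cite{CR,BRS,FK,RR} combine two hypotheses. A local one excludes small traps. A global one, the polynomial condition $(P)_M$ with $M\ge15d+5$, is a strong quantitative form of transience.

This paper deals with both hypotheses. We replace the global one by polynomial decay with an arbitrary positive exponent, in a single direction (Theorems~\ref{thmT} and~\ref{thmspeed}). This is weak enough to be checked for all Dirichlet environments with a drift (Theorem~\ref{thmdir}). For the local one, we show that the criterion conjectured in \cite{FK} is false, and remains false if the hypercube is replaced by the family of all finite sets (Theorem~\ref{thmex}).

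\subsection{Definition of the model}

Let $U=\{\pm e_1,\dots,\pm e_d\}$, with $d\ge2$ throughout. An environment $\omega$ attaches to each $x\in\Z^d$ a probability vector $(p^\omega(x,e))_{e\in U}$. Under $\bP$ these vectors are i.i.d.\ and \emph{elliptic}, meaning that all their entries are positive. The quenched law $P^\omega_x$ is that of the Markov chain $(X_n)$ started at $x$ which jumps from $y$ to $y+e$ with probability $p^\omega(y,e)$. The annealed law is $\PR=\int P_0^\omega\,d\bP$.

Put $\chi(x)=\max_{e\in U}\log(1/p^\omega(x,e))$. Condition $(E)_0$ of \cite{CR} requires that
\begin{equation}\label{E0}
\bE[e^{\eta\chi(0)}]<\infty\quad\text{for some }\eta\in(0,1].
\end{equation}
The environment is uniformly elliptic if $\chi(0)$ is bounded. For $\ell\in S^{d-1}$, the walk is transient in the direction $\ell$ if $X_n\cdot\ell\to\infty$, and ballistic in that direction if $\liminf X_n\cdot\ell/n>0$, in both cases $\PR$-a.s.

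\subsection{Former results and open questions}

Sznitman's condition $(T')^\ell$ \cite{Szn} asks that, for every $\gamma\in(0,1)$, every $\ell'$ near $\ell$ and every $b>0$, the walk leave the slab $\{-bL\le x\cdot\ell'\le L\}$ on the negative side with probability $O(e^{-cL^\gamma})$. Condition $(P)^\ell_M$ of \cite{BDR} only asks for a bound $L^{-M}$ on the probability of missing the front of a large box.

Under uniform ellipticity, $(T')$ implies ballisticity \cite{Szn}. It follows from $(P)_M$ when $M\ge15d+5$ \cite{BDR}, and Guerra \cite{Gue} lowered the required decay to $o(L^{1-d})$. A recent preprint of OpenAI \cite{OAI} proves that, under uniform ellipticity, directional transience alone implies ballisticity.

For elliptic environments, Campos and Ram\'irez \cite{CR} proved that $(E)_0$ and $(P)_M$ with $M\ge15d+5$ imply $(T')$. Under these two hypotheses, increasingly general local conditions for ballisticity were found in \cite{CR}, \cite{BRS} and \cite{FK}, the last being condition $(K)_1$ of Fribergh and Kious. Ram\'irez and Ribeiro \cite{RR} then showed that a moment of order larger than one for the exit time of a sufficiently large box is enough.

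Fribergh and Kious proved that the speed vanishes when the annealed exit time of a unit hypercube is not integrable, and they conjectured the converse. Whether the converse holds under $(P)_M$ is posed as an open question in \cite{RR}.

The main example of an environment that is not uniformly elliptic is the Dirichlet environment; see the survey \cite{ST2}. For $d\ge3$ its ballistic regime was found by Sabot \cite{Sab2}, using an invariant measure for the environment seen from the particle. That method does not cover $d=2$. In every dimension, Bouchet, Sabot and dos Santos \cite{BSS} conjectured that Sznitman's conditions hold as soon as the drift is nonzero. To our knowledge, $(T')$ was known only for part of these parameters.

\subsection{Plan of the article}

Section~\ref{secnot} fixes notation and lists the results we borrow. The theorems are stated in Section~\ref{secres} and discussed in Section~\ref{secdisc}. Section~\ref{secmain} contains the main proof. Section~\ref{secdir} treats Dirichlet environments and Section~\ref{seczero} constructs the counterexample. The letters $c$ and $C$ stand for positive finite constants that need not be the same at each occurrence.

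\section{Basic notations and regeneration times}\label{secnot}

We write $|x|$ for the $\ell^1$ norm, $B_R=[-R,R]^d\cap\Z^d$, and $\ex_A$ for the exit time of $A$. Given $\ell$, the \emph{height} of $x$ is $h(x)=x\cdot\ell/\|\ell\|_\infty$, so that $|h(x)|\le|x|$. We label $U$ so that $h(e_1)=1$ and $h(e_2)\ge0$. Set
\begin{gather*}
T_L=\inf\{n:h(X_n-X_0)\ge L\},\qquad \zeta_L=\inf\{n:|h(X_n-X_0)|\ge L\},\\
D=\inf\{n:h(X_n-X_0)<0\},\qquad b(L)=\PR[T_L<D<\infty].
\end{gather*}
We often use that quenched probabilities involving disjoint sets of sites are independent. In particular, at a time when the height sets a strict record, the walk stopped on falling below that record is, under $\PR$, an independent translate of the walk stopped at $D$.

\subsection{Regeneration times}

Assume transience in the direction $\ell$. Then $\PR[D=\infty]>0$ \cite{SZ}. For $H\ge0$ we make successive \emph{trials}, the first at time $T_H$. A trial fails if the walk later goes below its height at the trial time. If the maximal height at the moment of failure is $M$, the next trial is at time $T_{M+1}$. Let $\tau(H)$ be the time of the first successful trial.

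The number of trials is geometric with parameter $\PR[D=\infty]$. Given the past, a trial fails after a rise of $\sqrt L$ with probability $b(\sqrt L)$. After any other failure, the next trial is at most $\sqrt L+2$ higher. Hence, uniformly in $H$,
\begin{equation}\label{trial}
\PR[h(X_{\tau(H)})>H+L]\le Ce^{-c\sqrt L}+Cb(\sqrt L).
\end{equation}

The time $\tau_1=\tau(1)$ is the first regeneration time, and iterating the construction gives $\tau_1<\tau_2<\cdots$. Let $\hat\PR=\PR[\,\cdot\mid D=\infty]$ and $X^*=\max_{n\le\tau_1}|X_n|$. We use the following facts from \cite{SZ,Zer}; see also \cite[Section 2]{FK}. The pieces of trajectory between regeneration times, recentred at their starting points, are i.i.d.\ under $\hat\PR$. Under $\PR$ they are independent, and all but the first have their $\hat\PR$-law. Finally, $X_n/n\to0$ $\PR$-a.s.\ if $\hat\ES[\tau_1]=\infty$.

\subsection{Borrowed results}

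\begin{theorem}[{\cite[Theorem 1.1]{CR}, \cite{Szn}; see \cite[Section 5.2]{FK}}]\label{thmCR}
Assume $(E)_0$. Let $\mathcal C_L$ be the image of $(-L,L)\times(-L^3,L^3)^{d-1}$ under a rotation taking $e_1$ to $\ell$. If $\PR[X_{\ex_{\mathcal C_L}}\cdot\ell<L]\le L^{-(15d+5)}$ for all large $L$, then $(T')^\ell$ holds. If $(T')^\ell$ holds, the walk is transient in the direction $\ell$ and $X^*$ has moments of all orders.
\end{theorem}

\begin{theorem}[\cite{RR}]\label{thmRR}
Assume $(E)_0$ and $(T')^\ell$. For each $c>0$ there is $R$ such that $\ES[(\ex_{B_R})^{1+c}]<\infty$ implies $X_n/n\to v$ a.s.\ with $v\cdot\ell>0$, and $\ES[(\ex_{B_R})^{2+c}]<\infty$ implies the annealed and quenched functional central limit theorems with nondegenerate covariance. If $\ES[\ex_{B_R}]=\infty$ for some $R$, the speed is zero.
\end{theorem}

In a product of finitely many probability spaces, a set $W$ of coordinates is a \emph{witness} for an event at $\omega$ if every $\omega'$ that agrees with $\omega$ on $W$ belongs to the event. The van den Berg--Kesten--Reimer inequality reads as follows.

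\begin{theorem}[\cite{Rei,AGH}]\label{thmBKR}
Let $\mathcal B_1,\dots,\mathcal B_m$ be Borel events, not necessarily distinct, in a finite product of standard Borel probability spaces. The probability that they have pairwise disjoint witnesses is at most $\prod_i\bP[\mathcal B_i]$.
\end{theorem}

\section{Results}\label{secres}

\subsection{A transience criterion}

We say that $(W)^\ell$ holds if the walk is transient in the direction $\ell$ and
\begin{equation}\label{W}
\PR[T_L<D<\infty]=O(L^{-\varepsilon})\quad\text{for some }\varepsilon>0.
\end{equation}
The left side of \eqref{W} always tends to zero, so only the rate is an assumption. On $\{T_L<D<\infty\}$ we have $h(X_{\tau_1})\ge L$. By this and \eqref{trial}, condition \eqref{W} says exactly that the a.s.\ finite variable $X_{\tau_1}\cdot\ell$ has a moment of some positive order.

\begin{theorem}\label{thmT}
For a RWRE in an i.i.d.\ environment on $\Z^d$, $d\ge2$, satisfying $(E)_0$, the conditions $(W)^\ell$ and $(T')^\ell$ are equivalent.
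\end{theorem}

\subsection{A positive speed criterion}

Define the trapping exponent
\[
\kappa=\sup\bigl\{a\ge0:\ \ES[(\ex_{B_R})^a]<\infty\text{ for every }R\bigr\}.
\]

\begin{theorem}\label{thmspeed}
Assume $(E)_0$ and $(W)^\ell$.
\begin{enumerate}
\item If $\kappa>1$, then $X_n/n\to v$ $\PR$-a.s., with $v\cdot\ell>0$.
\item If $\kappa<1$, then $X_n/n\to0$ $\PR$-a.s.
\item If $\kappa>2$, then $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)$ converges in law to a nondegenerate Brownian motion, under $\PR$ and under $P_0^\omega$ for $\bP$-a.e.\ $\omega$.
\end{enumerate}
\end{theorem}

This contains the main theorem of \cite{FK}. Indeed, the hypotheses of that theorem give $(W)^\ell$, as well as a moment of order larger than one for $\tau_1$, which forces $\kappa>1$. The use of exit times of large boxes as the local condition is due to \cite{RR}. What is new in Theorem~\ref{thmspeed} is the global hypothesis.

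\subsection{Dirichlet environments}

Given positive parameters $(\alpha_e)_{e\in U}$, let $p^\omega(0,e)=g_e/\sum_{e'}g_{e'}$, where the $g_e$ are independent $\mathrm{Gamma}(\alpha_e,1)$ variables. Condition $(E)_0$ holds. Tournier \cite{Tou1} showed that
\begin{equation}\label{kdir}
\kappa=2\sum_{e\in U}\alpha_e-\max_{e\in U}(\alpha_e+\alpha_{-e}),
\end{equation}
and that the speed is zero when $\kappa\le1$.

\begin{theorem}\label{thmdir}
Let $d\ge2$ and suppose $\alpha_e>\alpha_{-e}$ for some $e\in U$. Then $(T')^e$ holds. Consequently, the walk is ballistic if and only if the number \eqref{kdir} exceeds $1$, and both central limit theorems hold if it exceeds $2$.
\end{theorem}

\subsection{Zero speed with integrable exit times}

\begin{theorem}\label{thmex}
Let $d\ge2$, $a\in(0,1]$ and $R,K\geq 1$. There is an elliptic i.i.d.\ environment satisfying $(E)_0$ and $(T')^{e_1}$ such that, from every starting point,
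\begin{enumerate}
\item the annealed exit time of $B_R$ has a finite moment of order $K$,
\item the annealed exit time of every finite set has a finite moment of order $a$,
\end{enumerate}
and yet $\hat\ES[\tau_1^a]=\infty$. In particular the speed is zero.
\end{theorem}

Property (1) disproves the conjecture of \cite{FK} and answers the question of \cite{RR} in the negative. Property (2) with $a=1$ shows that, in Theorem~\ref{thmspeed}, the condition $\kappa>1$ cannot be relaxed to integrability of all exit times.

\section{Discussion on the main results}\label{secdisc}

\subsection{Why is a small exponent enough?}

Theorem~\ref{thmT} rests on a lower bound for the quenched probability $u$ of never backtracking far. Suppose $u(0)$ is very small. We follow a route along which $u$ climbs to a value of order one. Condition \eqref{W} makes long steps of this route rare, so most of the climb takes place inside small clusters.

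Since $u$ is harmonic, a long path of low values of $u$ is attached to each cluster. A walk started on that path would typically miss the cluster and pass above it; this is where $d\ge2$ enters. Each layer between two level sets of $u$ must prevent this, in each of many annuli around the cluster. These obstructions use disjoint sites, so by Theorem~\ref{thmBKR} their costs add up. The total cost can then be made as large as we wish, whatever the value of $\varepsilon$.

\subsection{Why are unit hypercubes not enough?}

The heuristic in \cite{FK} moves the corners of a trap onto a hypercube. It presumes that each corner alone blocks the walk with the full strength of the trap. In our example, one end of the trap is closed by a single very rare site, and the other by a long row of weaker sites whose effects multiply. A small box cannot hold enough of the weaker sites to take advantage of the rare one.

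\subsection{What remains open?}

In view of \cite{OAI}, we expect that under $(E)_0$ directional transience alone implies \eqref{W}. We prove this only for Dirichlet environments. In general our argument needs the polynomial rate, both to count the routes and to find the clusters.

\section{Proof of Theorem~\ref{thmT} and Theorem~\ref{thmspeed}}\label{secmain}

In this section we assume $(E)_0$ and $(W)^\ell$. For $r\ge0$ let
\[
u_r(x)=P^\omega_x[h(X_n)\ge-r\text{ for all }n\ge0].
\]
This function is harmonic for the quenched walk at every site of height at least $-r$. The key estimate is the following.

\begin{proposition}\label{key}
For every $\beta>0$ there is $r$ such that $\bP[u_r(0)\le e^{-\beta n}]\le3e^{-n}$ for all large $n$.
\end{proposition}

\subsection{Spatial estimates}

We first control lateral displacements. The continuation from a tilted record used in the next proof is adapted from \cite[Section 2.2]{OAI}.

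\begin{lemma}\label{lateral}
There is $B\ge2$ such that $\PR[\max_{n\le\zeta_L}|X_n|>L^B]\le Ce^{-L}$ for all $L\ge2$.
\end{lemma}

\begin{proof}
For $a,L\ge1$ let
\[
F(a,L)=\{T_L<D,\ |X_n|\le a(1+h(X_n))\text{ for all }n\le T_L\}.
\]
We claim that $\PR[F(a,L)]\ge\pi>0$ implies
\begin{equation}\label{tilt}
\PR\Bigl[\max_{n\le\zeta_{2L}}|X_n|>jaL\Bigr]\le Ce^{-cj}\qquad(j>0),
\end{equation}
with constants depending on $\pi$ but not on $a$ or $L$.

Concatenating four translates gives $\PR[F(4a,4L)]\ge\pi^4$. Fix $e\in U$ and put $Y(x)=x\cdot e+8ah(x)$. For an integer $j\ge1$, suppose that $Y$ first reaches $[100aLj,\infty)$ before time $\zeta_{2L}$. The overshoot is at most $9a$. Let the walk then take the step $e_1$ and realize a translate of $F(4a,4L)$. The step raises $Y$ by at least $7a$, and afterwards $Y$ loses at most $4a$. So this continuation uses only new sites, and its conditional probability is at least $\bE[p^\omega(0,e_1)]\pi^4$. It leaves $\{|h|<2L\}$ while raising $Y$ by at most $73aL$, hence before $Y$ reaches $100aL(j+1)$. Iterating in $j$ and summing over $e$ proves \eqref{tilt}.

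By \eqref{trial}, \eqref{W} and the Borel--Cantelli lemma, a.s.\ $h(X_{\tau(2^{i-1})})\le2^i$ for all large $i$. So there are $c_1\in(0,1)$ and $0<\pi\le\bE[p^\omega(0,e_1)]$ such that the event
\[
\mathcal E=\{D=\infty,\ 1+h(X_n)\ge c_12^i\text{ for all }i\ge0\text{ and }n\ge T_{2^i}\}
\]
has probability at least $2\pi$. We show by induction that $\PR[F(Q^i,2^i)]\ge\pi$ for all $i\ge0$, provided $Q$ is large. This is clear for $i=0$. Assume it for $i\le k$. On $\mathcal E$, the event $F(Q^{k+1},2^{k+1})$ can fail only if $\max_{n\le\zeta_{2^{i+1}}}|X_n|>c_1Q^{k+1}2^i$ for some $i\le k$. By \eqref{tilt}, this has probability at most $\sum_{m\ge1}C\exp(-cc_1Q^m)\le\pi$, which completes the induction.

Finally, choose $i$ with $2^i<L\le2^{i+1}$ and apply \eqref{tilt} to $F(Q^i,2^i)$ with $j=L^2$.
\end{proof}

\begin{lemma}\label{visit}
There is $c_0\in(0,1)$ such that $\PR[D=\infty,\ X\text{ visits }w]\le C|w|^{-c_0}$ for all $w\neq0$.
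\end{lemma}

\begin{proof}
For $H\ge0$, let $N(H)$ be the number of visited sites with height in $[H-1,H+1]$. We first show that
\begin{equation}\label{section}
\hat\PR[N(H)>M]\le CM^{-c}\quad\text{uniformly in }H.
\end{equation}
For large $L$, let $\tau^-=\tau((H-L-2)_+)$ and $\tau^+=\tau(H+2)$. On $\{D=\infty\}$ we have $\tau^-=0$ if $H\le L+2$. By \eqref{trial}, outside an event of probability $CL^{-c}$, all visits to the heights $[H-1,H+1]$ occur during $[\tau^-,\tau^+]$, and the walk rises by less than $3L$ in that time. Apply Lemma~\ref{lateral} at each of the trials leading to $\tau^-$, whose expected number is bounded. Outside a further event of probability $Ce^{-L}$, the walk stays within $(3L)^B$ of $X_{\tau^-}$ during $[\tau^-,\tau^+]$. Then $N(H)\le CL^{Bd}$, and \eqref{section} follows.

We now work under $\hat\PR$, with $h(w)\ge0$ and $|w|$ large. By \eqref{trial} and Lemma~\ref{lateral}, $\hat\PR[X^*>t]\le Ct^{-c}$. Take $n=\lfloor|w|^{c'}\rfloor$ with $c'$ small. Then $w$ is visited by time $\tau_n$ with probability at most $n\hat\PR[X^*\ge|w|/n]\le C|w|^{-c}$.

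The law of $X_{\tau_1}$ charges a set $\Xi$ of three affinely independent points. To see this, consider the step sequences $(e_1)$ and $(e_1,-e_1,e_1,e_1)$, together with $(e_2)$ if $h(e_2)=1$ and $(e_2,e_1)$ otherwise. Let $\mathcal R=\{X_k-X_{\tau_n}:k\ge\tau_n\}$. Condition on $\mathcal R$, on which of the first $n$ regeneration increments lie in $\Xi$, and on the values of the others. Except with probability $Ce^{-cn}$, at least $cn$ increments lie in $\Xi$. Then $X_{\tau_n}$ is an injective affine image of a trinomial vector, so its atoms are at most $C/n$. Its height is within $n^{2/3}$ of the conditional mean, except with probability $Cn^{-1/3}$.

Call $x\in\mathcal R$ \emph{thin} if at most $n^{1/6}$ points of $\mathcal R$ have height within $1$ of $h(x)$. A unit interval of heights contains at most $n^{1/6}$ thin points. So $w-X_{\tau_n}$ is a thin point with probability at most $Cn^{2/3+1/6-1}+Cn^{-1/3}$. If it is a point of $\mathcal R$ that is not thin, then $N(h(w))>n^{1/6}$, and \eqref{section} applies.
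\end{proof}

\subsection{Attainability estimates}

For integers $L\ge0$ define
\begin{equation}\label{kernel}
K_L(z,y)=P^\omega_z[T_L<D,\ X_{T_L}=y],\qquad a_L(z)=\sum_yK_L(z,y).
\end{equation}
As $L\to\infty$, $a_L(z)$ decreases to $q(z)=P^\omega_z[D=\infty]$. For $\theta\in(0,1)$ put
\[
\sigma(z)=\inf\{L:a_L(z)<\theta\},\qquad k(z,y)=\frac{K_{\sigma(z)-1}(z,y)}{a_{\sigma(z)-1}(z)},\qquad\Phi(z,y)=\frac{1+|y-z|}{p^\omega(y,e_1)},
\]
with $k(z,\cdot)=0$ if $\sigma(z)=\infty$, that is, if $q(z)\ge\theta$. If $k(z,y)>0$ then $\sigma(z)-1=\lfloor h(y-z)\rfloor$. Therefore, for $h(y)\geq h(z)$,
\begin{equation}\label{local}
k(z,y)\text{ and }\Phi(z,y)\text{ depend only on the sites of }\{h(z)\le h<h(y)+1\}.
\end{equation}
Restarting the walk when its surviving mass falls below a threshold is the device used in \cite[Section 2.3]{OAI} to obtain a negative moment of $q$ under uniform ellipticity.

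\begin{lemma}\label{moment}
For Lebesgue-a.e.\ $\theta$,
\begin{equation}\label{limit}
\lim_{\lambda\downarrow0}\bE\Bigl[\sum_yk(0,y)\Phi(0,y)^\lambda\Bigr]=\bP[q(0)<\theta].
\end{equation}
Moreover, $\bE[q(0)^{-s}]<\infty$ for some $s\in(0,\eta]$.
\end{lemma}

\begin{proof}
We have $\{L<\sigma(0)<\infty\}=\{q(0)<\theta\le a_L(0)\}$. The integral over $\theta$ of the probability of this event is $b(L)$. Multiplying by $L^{\varepsilon/2}$ and summing over dyadic $L$ shows that, for a.e.\ $\theta$, the probability is $O(L^{-\varepsilon/2})$. Fix such a $\theta$. For large $t$ and $L=t^{\eta/(4B)}$, Lemma~\ref{lateral} and \eqref{E0} give
\begin{align*}
\bE\Bigl[\sum_yk(0,y)\1{\Phi(0,y)>t}\Bigr]
&\le CL^{-\varepsilon/2}+\theta^{-1}\sum_{0\le j<L}\bE\Bigl[\sum_yK_j(0,y)\1{\Phi(0,y)>t}\Bigr]\\
&\le CL^{-\varepsilon/2}+CL\bigl(e^{-L}+t^{-\eta/2}\bigr)\le Ct^{-c}.
\end{align*}
Dominated convergence yields \eqref{limit}.

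Now take such a $\theta$ smaller than $\bE[q(0)]$, so that $\bP[q(0)<\theta]<1$. Let $N\geq1$. If $\sigma(0)=\infty$, then $a_N(0)\ge\theta$. Otherwise,
\[
a_N(0)\ge\theta\sum_yk(0,y)\,p^\omega(y,e_1)\,a_N(y+e_1).
\]
By Jensen's inequality and \eqref{local},
\[
\bE[a_N(0)^{-s}]\le\theta^{-s}+\theta^{-s}\,\bE\Bigl[\sum_yk(0,y)\Phi(0,y)^s\Bigr]\,\bE[a_N(0)^{-s}].
\]
For $s\le\eta$ the left side is finite, as one sees from the straight path in the direction $e_1$. For small $s$, its coefficient on the right is less than one. This bounds $\bE[a_N(0)^{-s}]$ uniformly in $N$, and we let $N\to\infty$.
\end{proof}

We now construct the route along which $u_r$ increases.

\begin{proposition}\label{route}
There are $\theta\in(0,1)$ and $\Lambda,C_1<\infty$ with the following property. Let $r\ge0$, $n\ge1$, $\delta\in(0,\theta)$ and $V=\log(u_r\vee\delta)$. Outside an event of probability $2e^{-n}$, if $u_r(0)\le\delta$, there are $1\le m\le n$, sites $y_1,\dots,y_m$ of nonnegative height and numbers $v_0,\dots,v_m$ such that
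\begin{enumerate}
\item[(a)] $\sum_{i=1}^m\log(1+|y_i-y_{i-1}|)\le C_1n$, where $y_0=0$;
\item[(b)] $v_0=\log\delta$, $v_m\ge\log\theta$, and $V(y_i)\le v_{i-1}+\log(2/\theta)$ for $1\le i\le m$;
\item[(c)] $V(x)\ge v_i-\Lambda\log|x-y_i|$ whenever $1\le i\le m$ and $h(x)\ge h(y_i)+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S=\sum_{x\ne0}|x|^{-d-1}$. Since $q(0)>0$ a.s., Lemma~\ref{moment} lets us fix $\theta$, and then $\lambda\in(0,1)$, so that
\[
2e\,S\ \bE\Bigl[\sum_yk(0,y)\bigl(2\Phi(0,y)/\theta\bigr)^{2\lambda}\Bigr]\le\frac12.
\]
A \emph{route} of length $m\geq0$ is a sequence $z_0=0,y_1,z_1,\dots,y_m,z_m$ with $h(y_i)\ge h(z_{i-1})$ and $h(z_i)\ge h(y_i)+1$. Put $\mathcal L_m=\sum_{i=1}^m\log(2\Phi(z_{i-1},y_i)/\theta)$ and
\[
Z=\sum_{m\ge0}(2e)^m\sum_{\text{routes of length }m}e^{2\lambda\mathcal L_m}\prod_{i=1}^m\frac{k(z_{i-1},y_i)}{|z_i-y_i|^{d+1}}.
\]
For a fixed route, the factors with different $i$ are independent by \eqref{local}. Hence $\bE[Z]\le2$, and we may assume that $Z\le e^n$.

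Set $\Lambda=(d+1)/\lambda$. With $\omega$ fixed, we draw a random route. If $\sigma(z_{i-1})=\infty$, we stop at $z_{i-1}$. Otherwise the Markov property gives $u_r(z_{i-1})\ge\theta\sum_yk(z_{i-1},y)u_r(y)$. So the set
\[
\{y:V(y)\le V(z_{i-1})+\log(2/\theta)\}
\]
has mass at least $1/2$ under $k(z_{i-1},\cdot)$. Draw $y_i$ from $k(z_{i-1},\cdot)$ conditioned on this set. Then let $z_i$ be a minimizer of
\[
V(z)+\Lambda\log|z-y_i|\quad\text{over }\{z:h(z)\ge h(y_i)+1\}.
\]
A minimizer exists because $V$ is bounded. With $v_i=V(z_i)$, minimality gives (c).

Comparing $z_i$ with $y_i+e_1$, we get
\[
v_i+\Lambda\log|z_i-y_i|\le V(y_i)-\log p^\omega(y_i,e_1)\le v_{i-1}+\log(2\Phi(z_{i-1},y_i)/\theta).
\]
Since $v_m\ge\log\delta=v_0$, summing gives
\begin{equation}\label{jumps}
\Lambda\sum_{i=1}^m\log|z_i-y_i|\le\mathcal L_m.
\end{equation}
The probability that our random route begins with a given route of length $m$ is at most $2^m\prod_ik(z_{i-1},y_i)$. Let $M$ be its total length, and let $\tilde E$ denote expectation over the draws. By \eqref{jumps},
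\[
\sum_{m\ge0}\tilde E\bigl[e^{m+\lambda\mathcal L_m}\1{M\ge m}\bigr]\le Z\le e^n.
\]
So $M$ is a.s.\ finite, and some outcome has $M+\lambda\mathcal L_M\le n$. Take this outcome and $m=M$. Then $u_r(z_m)\ge q(z_m)\ge\theta$, which gives $m\ge1$ and (b). The triangle inequality and \eqref{jumps} bound the sum in (a) by $2\mathcal L_m\le2n/\lambda$.
\end{proof}

\subsection{Atypical quenched exit estimates}

Let $\gamma=c_0/(2d)$. For a site $x$ with $|x|=t$ large, define
\[
\Delta(x)=\{w:\ t^\gamma<|w|<t^{2B},\ h(x)\le h(w)<h(x)+2t\}.
\]
The \emph{top} of $\Delta(x)$ is the part of its outer boundary of height at least $h(x)+2t$. Let $f^\omega(x)$ be the $P_x^\omega$-probability of leaving $\Delta(x)$ through the top, and let
\[
\mathcal B(x)=\bigl\{\omega:\ f^\omega(x)\le2t^{-\Gamma}E^\omega_x[\ex_{\Delta(x)}]\bigr\},\qquad\Gamma=\frac{8(Bd+1)}{s}.
\]
This event depends only on the sites of $\Delta(x)$. Since $s\le\eta$,
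\begin{equation}\label{volume}
|\Delta(x)|\,t^{-\eta\Gamma/4}\le Ct^{-2}.
\end{equation}

\begin{lemma}\label{barrier}
There is $c_2>0$ such that $\bP[\mathcal B(x)]\le t^{-c_2\Gamma}$ whenever $t=|x|$ is large enough.
\end{lemma}

\begin{proof}
The difference $q(x)-f^\omega(x)$ is at most the $P_x^\omega$-probability that $D=\infty$ and the walk leaves $\Delta(x)$ elsewhere than through the top. By Lemmas~\ref{lateral} and~\ref{visit}, this probability has mean at most $Ct^{\gamma d-c_0}+Ce^{-t}\le Ct^{-c_0/2}$. Markov's inequality and Lemma~\ref{moment} give
\[
\bP[f^\omega(x)<t^{-c_0/4}]\le\bP[q(0)<2t^{-c_0/4}]+Ct^{-c_0/4}\le Ct^{-c}.
\]
The expected number of visits to a site $w$ is at most $1/(p^\omega(w,e_1)q(w+e_1))$, and these two factors are independent. As $s\le1$, the $s$-th moment of $E^\omega_x[\ex_{\Delta(x)}]$ is at most $Ct^{2Bd}$. Hence $2t^{-\Gamma}E_x^\omega[\ex_{\Delta(x)}]\ge t^{-1}$ has probability at most $Ct^{2Bd-s(\Gamma-1)}\le C/t$.
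\end{proof}

\subsection{Proof of Proposition~\ref{key}}

The number of sequences $(y_1,\dots,y_m)$ with $m\le n$ that satisfy (a) is at most
\[
\sum_{m\le n}e^{(d+1)C_1n}\Bigl(\sum_x(1+|x|)^{-d-1}\Bigr)^m\le e^{C_2n}.
\]
We choose, in this order, a large integer $A$, a small $\varrho>0$, a large integer $j_0$, and $j_1$ with $\varrho\sum_{j=j_0}^{j_1}1/j>C_1$. Constants denoted $C_A$ may depend on $A$, but not on $\varrho$, $j_0$ or $j_1$.

Fix an integer $G\ge2B/\gamma$. To each $j\in[j_0,j_1]$ attach the scales
\[
t_1=\lceil e^{2j}\rceil+1,\qquad t_{a+1}=t_a^G,\qquad\mu_a=\Gamma\log t_a\le C_Aj\qquad(1\le a\le A).
\]
Let $r$ be the value of $t_A$ for $j=j_1$, and write $u=u_r$. Take $n$ large and $\delta=e^{-\beta n}$. Suppose that $u(0)\le\delta$ and that the conclusion of Proposition~\ref{route} holds. It suffices to show that this has probability at most $e^{-n}$.

\step{Grouping the route into clusters}
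Let $N_j$ be the number of $i$ with $\log(1+|y_i-y_{i-1}|)\ge j$. By (a), $\sum_{j\ge1}N_j\le C_1n$. So $N_j\le\varrho n/j$ for some $j\in[j_0,j_1]$, and we take the least such $j$. Cut the sequence $y_1,\dots,y_m$ before each of these $N_j$ indices. Cut each resulting piece again after every $\lceil j/\varrho\rceil$ terms. This gives
\begin{equation}\label{nblocks}
N\le3\varrho n/j
\end{equation}
clusters of consecutive points, each of diameter at most $(j/\varrho)e^j\le e^{2j}$. All of this is determined by the sequence $(y_i)$.

For the $b$-th cluster, let $o_b$ be its first point and $i(b)$ its last index. For each $a\le A$ there is a site $x_{b,a}$ with
\[
|x_{b,a}-o_b|=t_a,\qquad u(x_{b,a})\le u(o_b).
\]
Otherwise the component of $o_b$ in $\{u\le u(o_b)\}$ would lie within distance $t_a\le r$ of $o_b$. The function $u$ would be harmonic on this finite set and larger than $u(o_b)$ on its boundary, contradicting the minimum principle.

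Let $\Delta_{b,a}$ and $\mathcal B_{b,a}$ be the translates by $o_b$ of $\Delta(x_{b,a}-o_b)$ and $\mathcal B(x_{b,a}-o_b)$. For fixed $b$, the sets $\Delta_{b,1},\dots,\Delta_{b,A}$ are disjoint by the choice of $G$.

\step{The increase of $u$ across the clusters}
Put $H_b=\max(v_0,v_{i(1)},\dots,v_{i(b)})$ and $H_0=v_0$. Consider the open intervals, possibly empty,
\[
J_b=\bigl(H_{b-1}+\log(2/\theta),\ v_{i(b)}-\Lambda\log(2t_A^{2B})\bigr).
\]
They are disjoint, since $J_b\subset(H_{b-1},H_b)$. Their lengths satisfy $|J_b|\ge H_b-H_{b-1}-C_Aj$. By (b) and \eqref{nblocks},
\[
\sum_b|J_b|\ge\beta n+\log\theta-C_A\varrho n.
\]
A point $w$ of the top of $\Delta_{b,a}$ satisfies $h(w)\ge h(o_b)+t_a\ge h(y_{i(b)})+1$ and $|w-y_{i(b)}|\le2t_A^{2B}$. Also, $J_b$ lies above $\log\delta$. So (b) and (c) give, when $J_b$ is not empty,
\begin{equation}\label{ends}
\log u(x_{b,a})\le\inf J_b,\qquad\log u\ge\sup J_b\ \text{ on the top of }\Delta_{b,a}.
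\end{equation}

For each $(b,a)$, choose $\lfloor|J_b|/(2\mu_a)\rfloor$ disjoint open intervals $I\subset J_b$ of length $2\mu_a$. If $\varrho$ is small enough, the resulting triples $(b,a,I)$ satisfy
\begin{equation}\label{total}
\sum_{(b,a,I)}|I|\ge A\beta n/2.
\end{equation}

\step{Each triple provides a witness}
Fix a triple and write $\mu=\mu_a$, $I=(v-\mu,v+\mu)$. Define
\[
g=\min(1,e^{-v-\mu/2}u),\qquad W=\Bigl\{w\in\Delta_{b,a}:\ u(w)<e^{v+\mu/2},\ \max_{e\in U}u(w+e)>e^{v-\mu/2}\Bigr\}.
\]
Let $\omega'$ be any elliptic environment that agrees with $\omega$ on $W$. Keeping the function $g$ computed from $\omega$, we have
\[
\sum_ep^{\omega'}(w,e)g(w+e)\le g(w)+e^{-\mu}\qquad(w\in\Delta_{b,a}).
\]
For $w\in W$ this follows from the harmonicity of $u$ and concavity. For $w\notin W$, either $g(w)=1$ or $g\le e^{-\mu}$ at all neighbours of $w$. By \eqref{ends}, $g(x_{b,a})\le e^{-\mu}$, and $g=1$ on the top of $\Delta_{b,a}$. Optional stopping now gives
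\[
P^{\omega'}_{x_{b,a}}[\text{leave }\Delta_{b,a}\text{ through the top}]\le e^{-\mu}\bigl(1+E^{\omega'}_{x_{b,a}}[\ex_{\Delta_{b,a}}]\bigr).
\]
Since $e^{-\mu}=t_a^{-\Gamma}$, we get $\omega'\in\mathcal B_{b,a}$. Thus $W$ is a witness for $\mathcal B_{b,a}$.

Because $u(w)\ge e^{-\chi(w)}\max_eu(w+e)$, every $w\in W$ satisfies
\begin{equation}\label{level}
v-\mu/2-\chi(w)<\log u(w)<v+\mu/2.
\end{equation}
Call the triple \emph{regular} if $\chi\le\mu/2$ on $W$. In that case $W\subset\Delta_{b,a}\cap\{\log u\in I\}$. Two different triples have disjoint intervals or disjoint domains. Hence the witnesses of the regular triples are pairwise disjoint.

To a triple that is not regular, assign a site $w\in W$ with $\chi(w)>\mu/2$. By \eqref{level}, $I$ is contained in $[\log u(w)-3\chi(w),\log u(w)+4\chi(w)]$. Triples assigned to the same site have disjoint intervals. So the intervals of the triples that are not regular have total length at most $7\Sigma$, where
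\[
\Sigma=\sum_w\chi(w)\,\1{\chi(w)>\mu_a/2\text{ for some }(b,a)\text{ with }w\in\Delta_{b,a}}.
\]
By \eqref{total}, at least one of the following holds:
\begin{enumerate}
\item[(i)] $\Sigma\ge A\beta n/28$;
\item[(ii)] there are integers $m_{b,a}\ge0$ with $\sum_{b,a}m_{b,a}\mu_a\ge A\beta n/8$ such that the events $\mathcal B_{b,a}$, each listed $m_{b,a}$ times, have pairwise disjoint witnesses.
\end{enumerate}

\step{Conclusion}
We bound the probabilities of (i) and (ii) for deterministic $(y_i)$ and $(x_{b,a})$. By independence, \eqref{E0} and \eqref{volume}, for $j_0$ large,
\[
\bE[e^{\eta\Sigma/2}]\le\exp\Bigl(C\sum_{b,a}|\Delta_{b,a}|e^{-\eta\mu_a/4}\Bigr)\le e^N\le e^n.
\]
So (i) has probability at most $\exp(n-\eta A\beta n/56)$. By Theorem~\ref{thmBKR} and Lemma~\ref{barrier}, a given array $(m_{b,a})$ occurs in (ii) with probability at most $\exp(-c_2\sum m_{b,a}\mu_a)$. Summing over arrays, (ii) has probability at most
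\[
e^{-c_2A\beta n/16}\prod_{b,a}\bigl(1-e^{-c_2\mu_a/2}\bigr)^{-1}\le\exp(n-c_2A\beta n/16).
\]
There are at most $e^{C_2n}$ choices of $(y_i)$. For each of them, by \eqref{nblocks}, there are at most $e^{C_AjN}\le e^n$ choices of $(x_{b,a})$. The total probability is therefore at most
\[
2\exp\Bigl((C_2+2)n-A\beta n\min\Bigl(\frac\eta{56},\frac{c_2}{16}\Bigr)\Bigr).
\]
The constants $C_2$, $\eta$ and $c_2$ do not depend on $A$. So this is at most $e^{-n}$ if $A$ was chosen large enough. \qed

\subsection{Estimates on the regeneration radius}

\begin{proof}[Proof of Theorem~\ref{thmT}]
By the last assertion of Theorem~\ref{thmCR}, $(T')^\ell$ implies $(W)^\ell$. Conversely, assume $(W)^\ell$ and fix $K$. By Proposition~\ref{key} and a union bound, there is $r$ such that, with probability at least $1-CL^{-K}$,
\[
P_x^\omega[h(X_n)\ge h(x)-r\text{ for all }n]\ge L^{-1/2}\qquad\text{for all }|x|\le(2L)^B.
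\]
To lose height $L$, the walk must lose more than $r$ at least $\lfloor L/(r+1)\rfloor$ times in succession. In such an environment, from any site, the probability of doing so without leaving $\{|x|\le(2L)^B\}$ is at most $(1-L^{-1/2})^{\lfloor L/(r+1)\rfloor}$. Applying this at times $0$ and $T_L$, and using Lemma~\ref{lateral}, we get
\begin{equation}\label{fast}
\PR[h(X_{\zeta_L})<0]+\PR[T_L<D<T_{2L}]\le CL^{-K}.
\end{equation}
Summing over $L,2L,4L,\dots$ gives $b(L)\le CL^{-K}$. As $K$ is arbitrary, \eqref{trial} shows that $h(X_{\tau_1})$ has all moments. If $h(X_{\tau_1})<L$ and $h(X_{\zeta_L})>0$, then $\tau_1\le\zeta_L$. So by \eqref{fast} and Lemma~\ref{lateral}, $X^*$ has all moments under $\PR$, and hence under $\hat\PR$.

Each regeneration piece increases $X\cdot\ell$ by at least $d^{-1/2}$. If $L$ is large and the first $\lceil\sqrt dL\rceil$ pieces all have radius less than $L$, the walk leaves $\mathcal C_L$ through its front. This fails with probability smaller than any power of $1/L$, so Theorem~\ref{thmCR} gives $(T')^\ell$.
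\end{proof}

Theorem~\ref{thmspeed} follows from Theorems~\ref{thmT} and~\ref{thmRR}.

\section{Dirichlet environments}\label{secdir}

We prove Theorem~\ref{thmdir}. Take $\ell=e=e_1$ and write $\alpha_\pm=\alpha_{\pm e_1}$. The walk is transient in the direction $e_1$ by \cite{ST1} and the zero--one laws of \cite{ZM,Bou}; see also \cite{Tou2}. By Theorems~\ref{thmT} and~\ref{thmspeed} and the results of \cite{Tou1} quoted above, it suffices to prove \eqref{W}.

We keep the notation \eqref{kernel} and write $a_L=a_L(0)$. Lemma~\ref{moment} relied on \eqref{W}, so we first need a substitute.

\begin{lemma}\label{dirmoment}
There is $s\in(0,\alpha_+)$ such that $\sup_L\bE[a_L^{-s}]<\infty$.
\end{lemma}

\begin{proof}
For $x$ of height $L\geq0$, let $\psi(x)$ be the $P^\omega_x$-probability of reaching height $-1$ before height $L+1$, and put $O(x)=\psi(x)/(1-\psi(x))$. Let $\bP'$ and $\bE'$ denote conditioning on all sites other than $x$. We claim that
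\begin{equation}\label{odds}
\bP'[O(x)>t]\le Ct^{-\alpha_+}\bE'[\psi(x)]\qquad(t\ge4d).
\end{equation}
Let $(g_e)$ be the Gamma variables at $x$. Decomposing into excursions from $x$ gives
\[
O(x)=\sum_{e\ne e_1}O_e,\qquad O_e=\frac{g_e\psi_e}{g_e\phi_e+g_{e_1}+Z_e},\qquad Z_e=\sum_{e'\ne e,e_1}g_{e'}\phi_{e'}.
\]
Here $\psi_e$ and $\phi_e$ are the probabilities, from $x+e$, of leaving $\{0\le h\le L\}$ at the bottom and at the top, respectively, before hitting $x$. They are constants under $\bP'$.

Let $t\ge2$. The event $\{O_e>t\}$ is empty unless $\phi_e\le\psi_e$, and it implies $g_{e_1}+Z_e<g_e\psi_e/t$. Substitute $g_{e_1}=2g/t$ and $g_e=2g'$. The last inequality implies $g+Z_e<g'\psi_e$. In particular $g<g'$, so that $e^{-2g/t-2g'}\le e^{-g-g'}$. Comparing Gamma densities, when $\phi_e\le\psi_e$ we get
\[
\bP'[O_e>t]\le2^{\alpha_++\alpha_e}t^{-\alpha_+}\bP'[g_{e_1}+Z_e<g_e\psi_e]\le Ct^{-\alpha_+}\bP'[O_e>1/2].
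\]
Since $O_e>1/2$ implies $\psi(x)>1/3$, this proves \eqref{odds}.

Fix $0<\theta<\PR[D=\infty]$ and let $\sigma=\inf\{L:a_L<\theta\}$, so that $\bP[\sigma<\infty]<1$. We have $a_{L+1}=\sum_xK_L(0,x)/(1+O(x))$. If $a_L\ge\theta$ and $a_{L+1}<\theta/(2+2t)$, then $K_L(0,\cdot)$ gives mass at least $\theta/2$ to $\{O>t\}$. Since $K_L(0,x)$ does not depend on the site $x$, \eqref{odds} gives
\[
\bP\Bigl[\sigma<\infty,\ a_\sigma<\frac{\theta}{2+2t}\Bigr]\le Ct^{-\alpha_+}\sum_{L\ge0}\bE[a_L-a_{L+1}]\le Ct^{-\alpha_+}.
\]
Hence $\bE[a_\sigma^{-s}\1{\sigma<\infty}]<1$ for small $s$. On $\{\sigma<\infty\}$ we have $a_N\ge\sum_xK_\sigma(0,x)a_N(x)$. Jensen's inequality and independence give
\[
\bE[a_N^{-s}]\le\theta^{-s}+\bE[a_\sigma^{-s}\1{\sigma<\infty}]\,\bE[a_N^{-s}].
\]
The left side is finite for $s<\alpha_+$, and the lemma follows.
\end{proof}

We next use the time reversal property of Dirichlet environments \cite{Sab1,ST1}, in a form that we derive for a slab. Let $\mathcal S=\{0\le h<L\}$, with $L\ge1$. Give each oriented edge $i=(x,x+e)$ entering $\mathcal S$ an independent $\mathrm{Gamma}(\alpha_e,1)$ variable $g_i$. For an edge $o$ leaving $\mathcal S$, put
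\[
F(i,o)=g_i\,P^\omega_{x+e}[\text{the walk leaves }\mathcal S\text{ through }o].
\]
Let $\varphi(x)=(L-1)e_1-x$ and $(x,y)^*=(\varphi(y),\varphi(x))$. The map $*$ preserves the direction of each edge, and it exchanges entering and leaving edges. We claim that
\begin{equation}\label{reversal}
(F(i,o))_{i,o}\ \text{ has the same law as }\ (F(o^*,i^*))_{i,o}.
\end{equation}
Indeed, $\bE[\prod_kF(i_k,o_k)]$ is a sum over families of paths, the $k$-th of which enters through $i_k$ and first leaves through $o_k$. Each family has weight
\[
\prod_{\text{edges }(x,x+e)}(\alpha_e)_{N(x,e)}\Big/\prod_{x\in\mathcal S}\Bigl(\sum_e\alpha_e\Bigr)_{N(x)},
\]
where $N(x,e)$ and $N(x)$ count crossings and visits, and $(\alpha)_N=\alpha(\alpha+1)\cdots(\alpha+N-1)$. Reversing the paths and applying $\varphi$ preserves this weight. The moments determine the law because $F(i,o)\le g_i$. This proves \eqref{reversal}.

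\begin{proof}[Proof of Theorem~\ref{thmdir}]
For $x$ of height $L-1$, $\psi(x)$ is the probability of leaving $\mathcal S$ at the bottom. Put $\pi_L^+=\bE[a_L]$ and $\pi^-_L=\bE[\psi((L-1)e_1)]$.

Fix an edge $i$ entering at the bottom, and sum $\bE[F(i,o)]$ over the edges $o$ leaving at the bottom. The result is $\alpha_+(1-\pi_L^+)$. By \eqref{reversal} and invariance under lateral translations, it equals the corresponding sum at the top. Hence
\begin{equation}\label{flux}
\alpha_+(1-\pi_L^+)=\alpha_-(1-\pi^-_L).
\end{equation}

Let $o=((L-1)e_1,Le_1)$, and let $\rho$ be the sum of $F(i,o)$ over the edges $i$ entering at the bottom. By \eqref{reversal}, $\rho$ has the law of $g\,a_L$, with $g$ an independent $\mathrm{Gamma}(\alpha_+,1)$ variable. So Lemma~\ref{dirmoment} gives $\bP[\rho<\delta]\le C_3\delta^s$ for all $\delta>0$, uniformly in $L$.

One way to realize $\{T_L<D<T_{L+1}\}$ is to cross $\mathcal S$, step back by $-e_1$, and leave $\mathcal S$ at the bottom. Using lateral invariance again,
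\[
\pi_L^+-\pi^+_{L+1}\ge c\sum_y\bE[K_L(0,y)\psi(y-e_1)]=\frac c{\alpha_+}\bE[\rho\,\psi((L-1)e_1)]\ge\frac{c\delta}{\alpha_+}(\pi_L^--C_3\delta^s).
\]
Choose $\delta$ with $C_3\delta^s=\pi_L^-/2$. By \eqref{flux}, $\pi^-_L-\pi^-_{L+1}\ge c(\pi_L^-)^{1+1/s}$, and therefore $\pi_L^-\le CL^{-s}$. A last use of \eqref{flux} gives
\[
b(L)=\pi_L^+-\lim_{N\to\infty}\pi_N^+=\frac{\alpha_-}{\alpha_+}\,\pi^-_L\le CL^{-s},
\]
which is \eqref{W}.
\end{proof}

\section{Zero-speed regime}\label{seczero}

We prove Theorem~\ref{thmex}, with $\ell=e_1$.

\step{The environment}
Fix $\vartheta=a/(2K|B_R|)$ and put $s_j=(1-\vartheta)^{j-1}$. Choose $n_0\ge10$ with $s_{n_0}\le\vartheta$. For $n\ge n_0$, let $w_{n,j}=\vartheta s_j$ for $1\le j<n$, and $w_{n,n}=s_n$. Then
\begin{equation}\label{weights}
\sum_{i=j}^nw_{n,i}=s_j,\qquad\vartheta s_j\le w_{n,j}\le\vartheta.
\end{equation}
Set $t_{n_0-1}=n_0$. For $n\ge n_0$, put $M_n=t_{n-1}$ and define $t_n$ by $t_n^{a\vartheta s_n/4}=M_n^n$. Thus $M_n\ge n$ and
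\begin{equation}\label{gap}
t_n^{-aw_{n,j}/4}\le M_n^{-n}.
\end{equation}

Let $[x_-,x_+,z]$ be the probability vector proportional to the following weights: $x_\pm$ on $\pm e_2$, $2z$ on $e_1$, and $z$ on every other direction. For each $n\ge n_0$, a site is
\begin{itemize}
\item a \emph{cap} of order $n$, with vector $[t_n^{-1},1,t_n^{-1}]$, with probability $M_n^{-n/2}t_n^{-a/2}$;
\item a \emph{valve} of order $n$ and index $j\in\{1,\dots,n\}$, with vector $[1,t_n^{-w_{n,j}},t_n^{-s_j}]$, with probability $M_nt_n^{-aw_{n,j}/2}$.
\end{itemize}
By \eqref{gap}, these probabilities add up to less than one. With the remaining probability the site has vector $[1,1,1]$.

\step{Verifying $(E)_0$ and $(T')$}
Take $\eta=a\vartheta/4$. By \eqref{weights} and \eqref{gap}, the sites of order $n$ contribute at most $C(M_n^{-n/2}+nM_n^{1-n})$ to $\bE[e^{\eta\chi(0)}]$. This is summable, so $(E)_0$ holds.

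The walk a.s.\ makes infinitely many steps $\pm e_1$. Indeed, by ellipticity it visits infinitely many sites, and at each new site such a step has a fixed annealed probability. Since $p^\omega(x,e_1)=2p^\omega(x,-e_1)$ everywhere, the signs of these steps are i.i.d., positive with probability $2/3$, and independent of the time $T$ of the first one. This way of forcing transience comes from \cite[Section 4.3]{FK}. It gives $b(L)\le2^{-L}$, so $(T')^{e_1}$ holds by Theorem~\ref{thmT}.

\step{Exit times of finite sets}
Let $S$ be a set of $m$ sites. If it contains no cap or valve, its exit time has a uniform exponential tail. Otherwise, let $n$ be the largest order present in $S$. Let $k$ be the number of caps of order $n$ in $S$, and let $w$ be the sum of $w_{n,j}$ over the valves of order $n$ in $S$.

From any point, the straight path in the direction $e_2$ leaves $S$ within $m$ steps, and it is followed with probability at least $cM_n^{-m}t_n^{-w}$. For the direction $-e_2$ the bound is $cM_n^{-m}t_n^{-k}$. Hence, for $\nu>0$,
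\[
E_x^\omega[(\ex_S)^\nu]\le CM_n^{\nu m}\,t_n^{\nu\min(k,w)}.
\]
There are at most $(n+2)^m$ arrangements of the sites of order $n$ in $S$, and each has probability at most $M_n^{m-nk/2}t_n^{-a(k+w)/2}$.

Suppose that $\nu=a$, or that $S=B_R$ and $\nu=K$. In both cases $\nu\min(k,w)\le a(k+w)/2$; in the second case this holds because $Kw\le K\vartheta m=a/2$. So an arrangement with $k\ge1$ contributes at most $CM_n^{(\nu+1)m-n/2}$ to the annealed moment. If $k=0$, then $\min(k,w)=0$ and a valve of order $n$ is present, so \eqref{gap} gives the same bound. Since
\[
\sum_n(n+2)^mM_n^{(\nu+1)m-n/2}<\infty,
\]
properties (1) and (2) follow.

\step{The long traps}
Let $\mathcal A_n$ be the event that $0$ is a cap of order $n$ and that $je_2$ is a valve of order $n$ and index $j$, for each $1\le j\le n$. By \eqref{weights}, $\bP[\mathcal A_n]=M_n^{n/2}t_n^{-a}$.

On $\mathcal A_n$, until it leaves the segment $\{0,e_2,\dots,ne_2\}$, the walk is a random walk on a network. The edge between $je_2$ and $(j+1)e_2$ has conductance $t_n^{-(w_{n,1}+\dots+w_{n,j})}$, which equals $1$ for $j=0$. By \eqref{weights}, every edge leaving the segment has conductance $1/t_n$ or $2/t_n$. So the effective conductance from $0$ to the outside is at most $Cn/t_n$, and so is the probability of leaving before returning to $0$. It follows that $P_0^\omega[T\ge t_n/n]\ge c$ on $\mathcal A_n$, for large $n$.

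Finally, $\tau_1\ge T$, and $T$ is independent of $\{D=\infty\}$. Therefore
\[
\hat\ES[\tau_1^a]\ge\ES[T^a]\ge c\,\bP[\mathcal A_n](t_n/n)^a=c\,M_n^{n/2}n^{-a}.
\]
Letting $n\to\infty$ gives $\hat\ES[\tau_1^a]=\infty$. As $a\le1$, the speed is zero. \qed

\end{document}
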